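\documentclass[11pt]{article}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\CCC}{\mathsf{BPP}^0}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\QS}{\mathsf{QS}}
\newcommand{\IIP}{\mathsf{IIP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bF}{\mathbb{F}}
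\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inn}[1]{\langle #1 \rangle}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\sdisc}{sdisc}
\DeclareMathOperator{\poly}{poly}

\title{Only Universal Oracles Simulate Randomized Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine which oracles allow deterministic protocols to simulate constant-cost randomized
communication. Either the oracle solves \emph{every} problem with one query, or some total problem of
constant randomized cost needs $\Omega(n)$ queries to it on $n$-bit inputs. The previous general result
was an $\omega(1)$ bound, for oracles with no large \textsc{Greater-Than} subproblem.

We also find the tight bound in terms of the oracle's VC dimension $d$. There is a total problem of
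randomized cost $O(\log d \log\log d)$ that needs $\Omega(n/d)$ queries, even nondeterministically,
whereas $O(n/d+\log d)$ queries to suitable oracles of VC dimension $d$ solve every problem. In
particular, $\BPP$ cannot be simulated by oracles whose sign-rank, support rank, or one-way quantum
communication cost is at most $n^{1-\epsilon}$.
\end{abstract}

\section{Introduction}

One way to explain the power of randomness in communication would be to find a subroutine that accounts
for all of it. Alice and Bob would run a deterministic protocol, and use randomness only inside an
\emph{oracle} that evaluates some fixed total function. This looks most plausible for the class $\CCC$ of
total problems whose public-coin randomized cost does not grow with the input length $n$. A sequence of
works has eliminated candidates for the oracle:
\begin{itemize}[leftmargin=*, itemsep=0pt]
\item[-] \textsc{Equality} does not simulate $\BPP$ \cite{CLV19} or $\CCC$ \cite{HHH23,HWZ22}. A
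constant-cost problem can need $\Omega(\sqrt n)$ \textsc{Equality} queries \cite{GHR25}, and to our
knowledge this has since been raised to $\Omega(n)$ \cite{GH26}.
\item[-] The \textsc{$k$-Hamming Distance} oracles do not simulate $\CCC$ \cite{FGHH25,GHR25}, and no single
\textsc{Integer Inner Product} oracle simulates $\BPP$ \cite{CLV19}.
\item[-] Fang, Hambardzumyan, Harms, and Hatami \cite{FHHH24} proved that $\CCC$ has no complete
problem. They showed that for every \emph{stable} oracle, meaning one with no large
\textsc{Greater-Than} subproblem, some constant-cost problem needs $\omega(1)$ queries.
\end{itemize}
The last result is the only one that treats a general class of oracles. It leaves open whether a stable
oracle could simulate $\CCC$ with, say, $\log\log n$ queries. It also does not apply to unstable oracles,
such as halfspaces in $\bR^d$ or arbitrary semialgebraic predicates.

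Some oracles do succeed, for an uninteresting reason. Call an oracle \emph{universal} if every Boolean
matrix is a legal query to it; \textsc{Set-Disjointness} is an example. Our first theorem says that all
other oracles fail, and that they fail to save more than a constant factor over sending the whole input.
Definitions are in Section~\ref{sec:prelim}.

\begin{theorem}
\label{thm:dichotomy}
Let $\cQ$ be any set of Boolean matrices. Then exactly one of the following holds:
\begin{enumerate}[itemsep=0pt]
\item $\cQ$ is universal, so one query to $\cQ$ solves every problem.
\item Some total problem with a constant-cost, one-sided error protocol requires $\Omega(n)$ queries to
$\cQ$, even nondeterministically.
\end{enumerate}
\end{theorem}

An oracle is non-universal exactly when its VC dimension is bounded, so the quantitative question is how
the power of an oracle depends on its VC dimension. Let $\cV_d$ be the set of \emph{all} Boolean matrices
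$M$ such that $M$ or its transpose has VC dimension at most $d$. Our main theorem defeats all of these
oracles at once, using a problem whose randomized cost is exponentially smaller than $d$.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that, for all $d \geq 4$ and $n \geq C d \log d \log\log d$, some
total $n$-bit problem $P$ satisfies:
\begin{enumerate}[itemsep=0pt]
\item $P$ has a one-sided error randomized protocol of cost at most $C \log d \log\log d$.
\item $P$ requires at least $n/(Cd)$ queries to $\cV_d$, even nondeterministically.
\end{enumerate}
\end{theorem}

The first bound is optimal up to the factor $\log\log d$, because a problem of randomized cost $o(\log d)$
belongs to $\cV_d$ and is solved by one query (Observation~\ref{obs:vc}). The second bound is optimal up to
a constant factor, even among problems with no efficient randomized protocol:

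\begin{theorem}
\label{thm:upper}
For all $d \geq 4$, every $n$-bit problem can be solved deterministically with $O(n/d + \log d)$ queries to
$\cV_d$.
\end{theorem}

So, against $\cV_d$, a problem of randomized cost $\widetilde O(\log d)$ is as hard as any problem at all.
Letting $d$ grow with $n$ gives the analogue of Theorem~\ref{thm:dichotomy} for the class $\BPP$ of total
problems with randomized cost $\poly\log n$.

\begin{corollary}
\label{cor:bpp}
Let $4 \leq d(n) \leq n$. The following are equivalent:
\begin{enumerate}[itemsep=0pt]
\item Every problem in $\BPP$ can be solved with $\poly\log n$ queries to $\cV_{d(n)}$.
\item Every problem can be solved with $\poly\log n$ queries to $\cV_{d(n)}$.
\item $d(n) \geq n/\poly\log n$.
\end{enumerate}
\end{corollary}

For example, for every $\epsilon \in (0,1)$ there is a single problem of randomized cost
$O(\log n\log\log n)$ that needs $\Omega(n^{\epsilon})$ queries, even if each query may be any total
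matrix of sign-rank at most $n^{1-\epsilon}$, of support rank at most $n^{1-\epsilon}$ over any field, or
with a one-way quantum protocol of cost $n^{1-\epsilon}$ in either direction. The threshold in
Corollary~\ref{cor:bpp} was previously reached for the specific oracle \textsc{$k$-Hamming Distance}
\cite[Theorem 1.5]{FHHH24}.

Our method also applies to \textsc{Integer Inner Product}, the problem $\IIP_k$ of deciding whether two
vectors in $\mathbb{Z}^k$ with $n$-bit entries are orthogonal.

\begin{theorem}
\label{thm:iip}
For every constant $d \geq 1$, $\IIP_{1200d}$ requires $\Omega(n)$ queries to $\cV_d$.
\end{theorem}

Since $\IIP_d \subseteq \cV_d$, this recovers the infinite hierarchy of \cite{CLV19}, with only a constant
factor between consecutive dimensions.

Section~\ref{sec:oracles} proves a general lower bound criterion. Section~\ref{sec:main} applies it to
obtain Theorems~\ref{thm:dichotomy}, \ref{thm:main} and~\ref{thm:iip}. Section~\ref{sec:upper} proves
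Theorem~\ref{thm:upper} and Corollary~\ref{cor:bpp}, and Section~\ref{sec:discussion} lists open problems.

\subsection{Preliminaries: Oracles and VC Dimension}
\label{sec:prelim}

Logarithms are in base 2, and $\bN$ includes $0$. We write $A \circ B$ for the entrywise product of two
matrices, $\E[A]$ for the average entry of $A$, and $\|A\|$ for its spectral norm. The \emph{density} of a
Boolean matrix $A$ is $\E[A]$.

\subsubsection{Oracle Protocols}

An \emph{$n$-bit problem} is a $2^n \times 2^n$ Boolean matrix $P$, whose rows are Alice's inputs and whose
columns are Bob's. We write $\sR(P)$ for its public-coin randomized cost with error $1/3$. Our one-sided
error protocols never err on 1-inputs.

We use the oracle model of \cite{FHHH24}, which does not limit the size of a query. For a set $\cQ$ of
Boolean matrices, $\QS(\cQ)$ is its closure under deleting, duplicating and permuting rows and columns. We
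say $\cQ$ is \emph{universal} if $\QS(\cQ)$ contains every Boolean matrix.

\begin{definition}[Oracle Cost]
A \emph{$\cQ$-protocol} is a binary decision tree. Each inner node holds a matrix $M$, and input $(x,y)$
branches there according to $M(x,y)$. The matrix $M$ either belongs to $\QS(\cQ)$ or depends on only one of
$x,y$; the second case is an ordinary bit of communication. The least depth of a $\cQ$-protocol computing
$P$ is $\sD^{\cQ}(P)$. Following \cite{GHR25}, the \emph{nondeterministic} cost $\sN^{\cQ}(P)$ is the least
value of $w + c$ such that $P$ is the OR of at most $2^w$ matrices $P_i$ with $\sD^\cQ(P_i) \leq c$.
\end{definition}

Clearly $\sN^\cQ(P) \leq \sD^\cQ(P)$. Duplicating rows and columns changes none of these costs, so any
matrix with at most $2^n$ rows and columns may be regarded as an $n$-bit problem.

\subsubsection{VC Dimension}

A set of columns of a Boolean matrix $M$ is \emph{shattered} if the rows of $M$ realize every 0/1 pattern on
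it. The VC dimension $\vc(M)$ is the largest size of a shattered set, and
\[
  \cV_d = \{ M : \vc(M) \leq d \text{ or } \vc(M^\top) \leq d \} .
\]
For $d \geq 1$, this set is closed under negation and under the operations defining $\QS$, and it contains
the matrices that depend on only one player's input. We record some standard facts.

\begin{observation}
\label{obs:vc}
\leavevmode
\begin{enumerate}[itemsep=0pt]
\item If $\cQ$ is not universal, then $\cQ \subseteq \cV_d$ for some constant $d$.
\item If $M \notin \cV_d$, then $\sR(M) = \Omega(\log d)$.
\item If $M$ has sign-rank at most $d$, or has the same support as a matrix of rank at most $d$ over some
field, then $M \in \cV_d$.
\item If $M$ has a bounded-error one-way protocol with $d$ bits or qubits, then $M \in \cV_{O(d)}$.
\end{enumerate}
\end{observation}

The first three items hold because, if $\vc(M) \geq v$, then every Boolean matrix with $v$ columns lies in
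$\QS(\{M\})$. This includes inner product modulo 2 on $\lfloor \log v \rfloor$ bits, the $v \times v$
identity matrix, and the $2^v \times v$ matrix of all patterns, which has sign-rank $v$. The fourth item is
from \cite{KNR99,Kla07}. By item (2), no problem in $\CCC$ is universal, so Theorem~\ref{thm:dichotomy}
implies that $\CCC$ has no complete problem.

\subsection{Proof Overview and Comparison to Prior Work}

\subsubsection{Prior Techniques}

The quantitative bounds in \cite{CLV19,HHH23,CHHS23,GHR25} use a property of the particular oracle, such as a
small $\gamma_2$-norm or a good partition into monochromatic rectangles. General oracles have no such
property. The incidence matrix of a finite projective plane has VC dimension 2, yet its monochromatic
rectangles have polynomially small density and its sign-rank is polynomial in its size \cite{AMY16}. The
Ramsey argument of \cite{FHHH24} needs much less structure, but it relies on stability and is not
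quantitative. Wang and Wu \cite{WW26} recently separated total $\BPP$ from $\mathsf{P}^{\mathsf{NP}}$. That
result is incomparable to ours, since our hard problems have one-sided error and so lie in
$\mathsf{P}^{\mathsf{NP}}$.

\subsubsection{Proof Overview}

The inputs reaching a leaf of a $\cV_d$-protocol form a \emph{cell}, which is an intersection of $q$
matrices from $\cV_d$. We must show that every cell contained in $P^{-1}(1)$ is very small.

A single matrix of VC dimension $d$ can be computed up to error $2^{-\kappa}$, under the uniform
distribution, from a message of $O(d\kappa)$ bits \cite{Hau95,KNR99}. Approximating the $q$ queries
separately costs $O(dq\kappa)$ bits. Since we need $\kappa \approx q$, this could prove only a square-root
lower bound. Instead, we expand each query as a telescoping sum of finer and finer corrections, and we
measure each correction \emph{inside the support of the corrections to the earlier queries}. The supports
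then shrink multiplicatively, so only terms of small total order matter. There are $2^{O(q+\kappa)}$ such
terms, and each is determined by messages of $O(d(q+\kappa))$ bits. Moreover, Alice and Bob can send these
messages simultaneously. The expansion of one query is Dudley's chaining \cite{Dud78}, in the form used for
set systems in discrepancy theory \cite{Mat99}. Truncating a product by total order is familiar from sparse
grids \cite{Smo63}.

It remains to find an easy problem whose 1-inputs are hidden from long simultaneous messages. For
Theorem~\ref{thm:dichotomy} we follow \cite{CLV19} in testing orthogonality in dimension $O(d)$, but over
the ring of functions on a curve with many rational points. Evaluating at a random point gives a
constant-cost protocol. This use of algebraic geometry codes is not new: see \cite{Rub18} for Merlin--Arthur
protocols and \cite{NOF26} for a recent separation in the number-on-forehead model.

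That problem has cost $O(d)$. To reach $\widetilde O(\log d)$, each player holds a polynomial map together
with an evaluation point for the \emph{other} player's map, and they compute the inner product of the two
values. The maps have degree $O(\log d)$ in $O(\log d)$ variables, so two short consecutive messages suffice
to test the answer. A long simultaneous message does not help, because its sender does not know where the
map will be evaluated.

\section{Lower Bounds Against Arbitrary Oracles}
\label{sec:oracles}

This section reduces lower bounds against $\cV_d$ to a discrepancy estimate that makes no mention of
oracles.

\begin{definition}[Simultaneous Discrepancy]
For a complex matrix $H$ and an integer $L \geq 0$, let
\[
  \sdisc_L(H) = \max_{T,U} \big| \E[H \circ T \circ U] \big| ,
\]
where $T$ and $U$ range over matrices with entries in $\{0,\pm 1\}$ such that $T$ has at most $2^L$ distinct
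rows and $U$ has at most $2^L$ distinct columns.
\end{definition}

One can think of Alice naming her row of $T$ while Bob names his column of $U$. Each then outputs a value in
$\{0,\pm1\}$, and the two values are multiplied.

\begin{lemma}
\label{lem:criterion}
Let $d \geq 1$ and $m \geq 2$ be integers, and let $P$ be a Boolean matrix of density at least $2^{-m}$.
Suppose there is a complex matrix $H$, with entries of modulus at most 1, such that $H(x,y) = 1$ whenever
$P(x,y)=1$, and
\[
  \sdisc_{67dm}(H) \leq 2^{-32m} .
\]
Then $\sN^{\cV_d}(P) > m$.
\end{lemma}

\subsection{Setup: Cells and the Packing Lemma}

\begin{definition}[Cell]
A \emph{cell of depth $q$} is an entrywise product of $q$ matrices from $\cV_d$.
\end{definition}

The all-1 matrix is in $\cV_d$, and $\cV_d$ is closed under negation. So the inputs that reach a given leaf
of a $\cV_d$-protocol of depth at most $q$ form a cell of depth $q$. The only property of VC dimension that
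the lower bound uses is the following.

\begin{theorem}[Packing lemma \cite{Hau95}]
\label{thm:haussler}
Let $\cF$ be a family of subsets of a finite nonempty set $B$, of VC dimension at most $d$, where
$d \geq 1$. Let $0 < \epsilon \leq 1$. If any two distinct members of $\cF$ differ in more than
$\epsilon |B|$ elements, then $|\cF| \leq e(d+1)(2e/\epsilon)^d$.
\end{theorem}

This bound is at most $(32/\epsilon)^d$. Taking a maximal separated subfamily, we see that every family
$\cF$ of VC dimension at most $d$ has a subfamily of size at most $(32/\epsilon)^d$ that approximates each
member of $\cF$ to within $\epsilon |B|$ elements.

\subsection{Proof of Lemma~\ref{lem:criterion}}

For $j \in \bN^q$, write $|j| = j_1 + \dots + j_q$. We first decompose a cell whose queries all have small VC
dimension in the same orientation.

\begin{claim}
\label{claim:decomposition}
Let $q \geq 0$, and let $M_1, \dots, M_q$ be Boolean matrices on $X \times Y$ with $\vc(M_i) \leq d$. Then
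\[
  M_1 \circ \dots \circ M_q = \sum_{j \in \bN^q} T_j ,
\]
where only finitely many terms are nonzero, and each $T_j$ is a $\{0,\pm1\}$-matrix such that:
\begin{enumerate}[itemsep=0pt]
\item $T_j$ has at most $2^{d(2|j| + 11q)}$ distinct rows.
\item Each row of $T_j$ has at most $2^{q - |j|}|Y|$ nonzero entries.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim]
We use induction on $q$. For $q = 0$, the single term is the all-1 matrix. For $q \geq 1$, let $T_j$, with
$j \in \bN^{q-1}$, be a term in the decomposition of $M_1 \circ \dots \circ M_{q-1}$. We will write
$T_j \circ M_q = \sum_{i \geq 0} T_{(j,i)}$, treating each distinct row of $T_j$ separately.

Fix a vector $\tau$ that occurs as a row of $T_j$, and let $B \subseteq Y$ be its support. If $B$ is empty,
set the corresponding rows of every $T_{(j,i)}$ to zero. Otherwise, for each $x$ with
$T_j(x,\cdot) = \tau$, let
\[
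  S(x) = \{ y \in B : M_q(x,y) = 1\} .
\]
These subsets of $B$ form a family of VC dimension at most $d$. For each $i \geq 1$,
Theorem~\ref{thm:haussler} gives a family $\cF_i$ of at most $2^{d(i+5)}$ subsets of $B$, and sets
$S_i(x) \in \cF_i$, with
\[
  |S_i(x) \,\triangle\, S(x)| \leq 2^{-i}|B| .
\]
The same bounds hold for $i=0$ with $\cF_0 = \{\emptyset\}$ and $S_0(x) = \emptyset$. Define
\[
  T_{(j,i)}(x,y) = \tau(y) \big( \one_{S_{i+1}(x)}(y) - \one_{S_i(x)}(y) \big) .
\]
We have $S_i(x) = S(x)$ as soon as $2^i > |B|$. So the sum over $i$ is finite, and it telescopes to
$\tau(y) M_q(x,y)$.

Each $\tau$ gives rise to at most $|\cF_i||\cF_{i+1}| \leq 2^{d(2i+11)}$ distinct rows of $T_{(j,i)}$. Each
of them has at most $(2^{-i} + 2^{-i-1})|B| \leq 2^{1-i}|B|$ nonzero entries. Multiplying these two factors
by the inductive bounds for $T_j$ gives (1) and (2).
\end{proof}

\begin{claim}
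\label{claim:cell}
Let $\Gamma$ be a cell of depth $q$, and let $H$ have entries of modulus at most 1. For every integer
$\kappa \geq 0$,
\[
  \big|\E[H \circ \Gamma]\big| \leq 2^{\kappa+q} \cdot \sdisc_{d(2\kappa + 11q)}(H) + 2^{4q - \kappa/4} .
\]
\end{claim}

\begin{proof}[Proof of claim]
Write $\Gamma = \Gamma' \circ \Gamma''$. Here $\Gamma'$ is a product of $q'$ matrices of VC dimension at most
$d$, and $\Gamma''$ is a product of $q'' = q - q'$ matrices whose transposes have VC dimension at most $d$.
Apply Claim~\ref{claim:decomposition} to $\Gamma'$ and to the transpose of $\Gamma''$. This gives
\[
  \Gamma = \sum_{j = (j',j'') \in \bN^q} T_{j'} \circ U_{j''} ,
\]
where the matrices $U_{j''}$ satisfy (1) and (2) with columns in place of rows.

There are $\binom{\kappa+q}{q} \leq 2^{\kappa+q}$ indices with $|j| \leq \kappa$. By (1), each contributes at
most $\sdisc_{d(2\kappa+11q)}(H)$ to $|\E[H\circ\Gamma]|$.

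By (2), the fraction of nonzero entries in $T_{j'} \circ U_{j''}$ is at most
\[
  \min\big(2^{q' - |j'|},\, 2^{q''-|j''|}\big) \leq 2^{(q - |j|)/2} .
\]
So the remaining indices contribute at most
\[
  \sum_{|j| > \kappa} 2^{(q-|j|)/2}
  \leq 2^{q/2 - \kappa/4} \sum_{j \in \bN^q} 2^{-|j|/4}
  = 2^{-\kappa/4} \left( \frac{\sqrt 2}{1 - 2^{-1/4}} \right)^{q}
  \leq 2^{4q - \kappa/4} . \qedhere
\]
\end{proof}

Now suppose that $\sN^{\cV_d}(P) \leq m$. Then $P^{-1}(1)$ is a union of at most $2^m$ cells of depth $m$, so
one of these cells $\Gamma$ has density at least $2^{-2m}$. Since $H = 1$ on $\Gamma$,
Claim~\ref{claim:cell} with $q = m$ and $\kappa = 28m$ gives
\[
  2^{-2m} \leq \E[\Gamma] = \E[H \circ \Gamma] \leq 2^{29m} \cdot 2^{-32m} + 2^{4m - 7m} = 2^{1-3m} .
\]
This is false for $m \geq 2$, which proves Lemma~\ref{lem:criterion}. \qed

\section{Main Results: Easy Problems that Defeat Every Oracle}
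\label{sec:main}

\subsection{Setup: Rings with Many Evaluation Points}

We need an analogue of the ring of univariate polynomials in which identity testing works over a field
whose size is independent of the degree. It comes from the classical modular curves.

\begin{theorem}[\cite{Iha81,TVZ82}]
\label{thm:modular}
For distinct primes $p \geq 7$ and $N$, the curve $X_0(N)$ is a smooth, projective, geometrically irreducible
curve over $\bF_{p^2}$. It has genus at most $(N+1)/12$, and it has at least $(p-1)(N+1)/12$ rational points.
\end{theorem}

The next lemma contains everything that we use about these curves.

\begin{lemma}
\label{lem:ring}
Let $p \geq 7$ be prime, let $D \geq 2$ be an integer, and put $\Lambda = p^{2D}$. There are a field $K$,
finite additive subgroups $R_1 \subseteq R_2 \subseteq \dotsb$ of $K$ whose union is a subring $R$, and a
finite nonempty set $\Pi$ of ring homomorphisms $R \to \bF_{p^2}$, such that for all $i,j \geq 1$:
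\begin{enumerate}[itemsep=0pt]
\item $1 \in R_1$ and $R_i R_j \subseteq R_{i+j}$.
\item $\Lambda^{i - 1/2} \leq |R_i| \leq \Lambda^{i+1/2}$.
\item Every nonzero $f \in R_i$ satisfies $\Pr_{\pi \in \Pi}[\pi(f) = 0] \leq 8i/(p-5)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bertrand's postulate, each of the intervals $(3D/2, 3D]$ and $(3D,6D)$ contains a prime. So there is a
prime $N \neq p$ with $3D/2 \leq N+1 \leq 6D$. The curve $X_0(N)$ has genus $g \leq D/2$ and at least
$(p-1)D/8$ rational points. Let $K$ be its function field over $\bF_{p^2}$, and fix one rational point
$\infty$. Let $R_i$ consist of the functions with a pole of order at most $iD$ at $\infty$ and no other
poles. Let $\Pi$ consist of the evaluation maps at the other rational points, so that
$|\Pi| \geq (p-1)D/8 - 1 \geq (p-5)D/8$.

Item (1) is immediate. By the Riemann--Roch theorem, the dimension of $R_i$ over $\bF_{p^2}$ is between
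$iD + 1 - g$ and $iD+1$, which gives (2). A nonzero function in $R_i$ has at most $iD$ zeros, which gives
(3).
\end{proof}

For $a,b \in K^k$, write $\inn{a,b} = \sum_i a_i b_i$.

\begin{lemma}
\label{lem:character}
For every $h \geq 1$ there is an additive character $\chi$ of $R_{2h}$ such that, for every $k$, the matrix
$\big(\chi(\inn{a,b})\big)_{a,b \in R_h^k}$ has spectral norm $|R_h|^{k/2}$.
\end{lemma}

\begin{proof}
For nonzero $c \in R_h$, the set $cR_h$ is a subgroup of $R_{2h}$ of size $|R_h|$. A uniformly random
character of $R_{2h}$ is trivial on this subgroup with probability $1/|R_h|$. There are only $|R_h|-1$
choices of $c$, so some character $\chi$ is nontrivial on all these subgroups. For distinct
$a,a' \in R_h^k$, the character $b \mapsto \chi(\inn{a-a',b})$ of $R_h^k$ is then nontrivial, and it sums to
zero. So the rows of the matrix are orthogonal, and each has length $|R_h|^{k/2}$.
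\end{proof}

\subsection{Only Universal Oracles Simulate \texorpdfstring{$\CCC$}{BPP0}}

For constant $d$, it is enough to bound the simultaneous discrepancy by the spectral norm.

\begin{lemma}
\label{lem:spectral}
Let $d \geq 1$ and $\Lambda \geq 4$, and let $P$ be a Boolean matrix on $X \times Y$ of density at least
$\Lambda^{-5/2}$. Suppose that $H$ has entries of modulus at most 1, equals 1 on $P^{-1}(1)$, and satisfies
$\|H\| \leq \Lambda^{-300d}\sqrt{|X||Y|}$. Then $\sN^{\cV_d}(P) > \frac52 \log \Lambda$.
\end{lemma}

\begin{proof}
Let $T,U$ be as in the definition of $\sdisc_L$. Partition $X$ into classes $A_i$ according to the rows of
$T$, and $Y$ into classes $B_j$ according to the columns of $U$. On $A_i \times B_j$, the matrix $T$ depends
only on $y$ and $U$ depends only on $x$. So the entries of $H \circ T \circ U$ on this rectangle have a sum of
modulus at most $\|H\|\sqrt{|A_i||B_j|}$. By Cauchy--Schwarz, $\sum_i \sqrt{|A_i|} \leq \sqrt{2^L|X|}$, and
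likewise for the $B_j$. Hence $\sdisc_L(H) \leq 2^L \Lambda^{-300d}$.

Take $m = \lceil \frac52 \log\Lambda \rceil \leq 3 \log \Lambda$. Then
$\sdisc_{67dm}(H) \leq 2^{67dm - 100dm} \leq 2^{-32m}$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
The two alternatives exclude each other. Suppose that $\cQ$ is not universal. Then $\cQ \subseteq \cV_d$ for
some constant $d \geq 1$, and so $\sN^\cQ \geq \sN^{\cV_d}$. Put $k = 1200d$, and apply
Lemma~\ref{lem:ring} with $p = 53$ and any $D \geq 2$. For $a,b \in R_1^k$, define
\[
  P(a,b) = 1 \iff \inn{a,b} = 0 .
\]
To compute $P$, the players draw a shared random $\pi \in \Pi$. Alice sends $\pi(a) \in \bF_{53^2}^k$, and Bob
accepts if $\inn{\pi(a),\pi(b)} = 0$. This costs $O(d)$ bits. Since $\inn{a,b} \in R_2$, the protocol has
one-sided error at most $16/48 = 1/3$.

For each $a$, the map $b \mapsto \inn{a,b}$ is a group homomorphism into $R_2$. So $P$ has density at least
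$1/|R_2| \geq \Lambda^{-5/2}$. Let $H(a,b) = \chi(\inn{a,b})$, with $\chi$ from Lemma~\ref{lem:character} for
$h=1$. Then $H = 1$ on $P^{-1}(1)$, and
\[
  \|H\|/|R_1|^k = |R_1|^{-k/2} \leq \Lambda^{-k/4} = \Lambda^{-300d} .
\]
Lemma~\ref{lem:spectral} gives $\sN^{\cV_d}(P) > \frac52 \log\Lambda$. Finally, $P$ has at most
$\Lambda^{3k/2}$ rows and columns. For large $n$, choose the largest $D$ with $\Lambda^{3k/2} \leq 2^n$. Then
$P$ is an $n$-bit problem and $\log \Lambda = \Omega(n/d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iip}]
Put $k = 1200d$, $M = 2^{n-1}-1$ and $\Lambda = 2M+1$. Let $P(a,b) = 1$ if and only if $\inn{a,b} = 0$, for
$a,b \in \{-M,\dots,M\}^k$. For uniform $a,b$, the sums of the first and last $k/2$ terms of $\inn{a,b}$ are
independent, symmetric and identically distributed, and they take at most $kM^2+1$ values. So they cancel
with probability at least $1/(kM^2+1)$, which exceeds $\Lambda^{-5/2}$ for large $n$. The matrix
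$H(a,b) = \exp(2\pi i \inn{a,b}/\Lambda)$ equals 1 on $P^{-1}(1)$ and has orthogonal rows, so
$\|H\|/\Lambda^k = \Lambda^{-k/2}$. Now apply Lemma~\ref{lem:spectral}.
\end{proof}

\subsection{Hashing with Polynomials of Logarithmic Degree}

We turn to Theorem~\ref{thm:main}. Fix $d \geq 4$ and $D \geq 2$, and set
\[
  k = 700, \qquad t = \lceil \log d \rceil + 4, \qquad \ell = 33kt .
\]
Choose a prime $p$ with $500t < p \leq 1000t$, apply Lemma~\ref{lem:ring}, and put
\[
  W = \Lambda^t, \qquad \theta = W^{-7k} .
\]
By Lemma~\ref{lem:ring}(2),
\begin{equation}
\label{eq:sizes}
  |R_{9t}| \geq W^8, \qquad |R_{10t}| \leq W^{10.5}, \qquad |R_{20t}| \leq W^{20.5} .
\end{equation}

Let $\cG$ be the additive group of $k$-tuples of multilinear polynomials in $\ell$ variables, of degree at
most $t$, with coefficients in $R_{9t}$. Each $x \in \cG$ defines a map $R_1^\ell \to R_{10t}^k$. We will view
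$x(y)$ as a hash value of $x$ with seed $y$. The next lemma finds a set of inputs, about $d$ times as long as
the hash values, on which collisions are rare.

\begin{lemma}
\label{lem:hash}
There is a set $\cH \subseteq \cG$ of size $W^{9kd}$ such that, for all distinct $x,x' \in \cH$,
\[
  \Pr_{y \in R_1^\ell}\big[x(y) = x'(y)\big] \leq \theta .
\]
\end{lemma}

The Schwartz--Zippel lemma would bound the collision probability only by $t/|R_1|$, which is far larger than
$\theta$. We show instead that all but a tiny fraction of the elements of $\cG$ have very few zeros.

\begin{proof}
For $y \in R_1^\ell$, let $\Phi(y)$ be the vector of values at $y$ of all multilinear monomials of degree at
most $t$. The following claim uses the standard-monomial argument behind algebraic proofs of the
Sauer--Shelah lemma (see \cite{ARS02}, and \cite{NW15} for related bounds).

\begin{claim}
\label{claim:footprint}
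If $E$ is a $K$-linear subspace of dimension less than $2^t$, then $\Pr_y[\Phi(y) \in E] \leq W^{-8k}$.
\end{claim}

\begin{proof}[Proof of claim]
Let $B = \{y \in R_1^\ell : \Phi(y) \in E\}$. Order all monomials in $Y_1,\dots,Y_\ell$ first by degree and
then lexicographically. Call a monomial \emph{standard} if, as a function on $B$, it is not a $K$-linear
combination of smaller monomials. Every function $B \to K$ is given by a polynomial, so the standard
monomials form a basis of $K^B$, and there are exactly $|B|$ of them. A multiple of a non-standard monomial
is non-standard, so every divisor of a standard monomial is standard. Every exponent in a standard monomial
is less than $|R_1|$, because $\prod_{c \in R_1}(Y_i - c)$ vanishes on $B$.

Suppose that a standard monomial involves at least $t$ variables. Then the $2^t$ multilinear monomials in $t$
of those variables are standard, and hence linearly independent on $B$. So the vectors $\Phi(y)$ with
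$y \in B$ span a space of dimension at least $2^t$, which is impossible.

Therefore $|B| \leq \binom{\ell}{t}|R_1|^t \leq 2^\ell |R_1|^t$. Using $\Lambda \geq 16$ and
$|R_1| \geq \Lambda^{1/2}$,
\[
  \frac{|B|}{|R_1|^\ell} \leq \Lambda^{\ell/4} \cdot \Lambda^{-(\ell - t)/2}
  = \Lambda^{-33kt/4 + t/2} \leq W^{-8k} . \qedhere
\]
\end{proof}

For $x \in \cG$, let $\zeta(x) = \Pr_y[x(y) = 0]$. Put $s = 10d$, so that $s < 2^t$. We bound the $s$-th
moment of $\zeta(x)$ for uniform $x \in \cG$.

Fix $y_1, \dots, y_s$, and let $\rho$ be the rank of $\Phi(y_1), \dots, \Phi(y_s)$ over $K$. For one
polynomial, vanishing at all the $y_i$ imposes $\rho$ independent linear conditions on its coefficients.
These conditions determine $\rho$ of the coefficients from the others, so they hold with probability at most
$|R_{9t}|^{-\rho} \leq W^{-8\rho}$. The $k$ polynomials in $x$ are independent, so
\[
  \E_x[\zeta(x)^s] = \E_{y_1,\dots,y_s} \Pr_x\big[x(y_1) = \dots = x(y_s) = 0\big]
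  \leq \E_{y_1,\dots,y_s}\big[W^{-8k\rho}\big] .
\]
Reveal the $y_i$ one at a time. By Claim~\ref{claim:footprint}, whatever the earlier points are, the next
point fails to increase the rank with probability at most $W^{-8k}$. So each step multiplies the expectation
of $W^{-8k\rho}$ by at most $2W^{-8k}$, and $\E_x[\zeta(x)^s] \leq (2W^{-8k})^s$. By Markov's inequality,
\[
  \Pr_x[\zeta(x) > \theta] \leq (2W^{-k})^s \leq W^{-10(k-1)d} \leq W^{-9kd} .
\]
Now build $\cH$ greedily, as in the Gilbert--Varshamov bound. Choose any remaining $x \in \cG$, and discard
all $x'$ with $\zeta(x - x') > \theta$, including $x$ itself. Each step discards at most a $W^{-9kd}$ fraction
of $\cG$, so we can make $W^{9kd}$ choices.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Alice receives $(x,u) \in \cH \times R_1^\ell$, and Bob receives $(w,y) \in \cH \times R_1^\ell$. Define
\[
  Z = \inn{x(y),\, w(u)} \in R_{20t} .
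\]
Let $z^*$ be a most frequent value of $Z$ over all inputs, and define the total problem
\[
  P\big((x,u),(w,y)\big) = 1 \iff Z = z^* .
\]

\begin{claim}
\label{claim:protocol}
$P$ has a one-sided error protocol of cost $O(\log d \log\log d)$.
\end{claim}

\begin{proof}[Proof of claim]
The players draw a shared random $\pi \in \Pi$, and Bob sends $\pi(y) \in \bF_{p^2}^\ell$. Since $\pi$ is a
ring homomorphism, Alice can compute $\pi(x(y))$ from $x$ and $\pi(y)$. She sends $\pi(x(y))$ and $\pi(u)$.
Bob computes $\pi(w(u))$ in the same way, and accepts if $\pi(Z) = \pi(z^*)$. If $Z \neq z^*$, he accepts
with probability at most $160t/(p-5) < 1/3$. In total they send $2\ell + k$ elements of $\bF_{p^2}$, which
is $O(t \log t)$ bits.
\end{proof}

For the lower bound, put $m = \lceil 20.5 \log W \rceil \leq 21 \log W$ and $L = 67dm$. By \eqref{eq:sizes},
$P$ has density at least $2^{-m}$. Take $\chi$ from Lemma~\ref{lem:character} with $h = 10t$, and let
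$H = \chi(Z - z^*)$. Then $H = 1$ on $P^{-1}(1)$. We will use the inequality
\begin{equation}
\label{eq:large}
  2^L/\theta \leq W^{1407d + 4900} \leq W^{6300d} = |\cH| .
\end{equation}

\begin{claim}
\label{claim:sdisc}
$\sdisc_L(H) \leq W^{-k}$.
\end{claim}

\begin{proof}[Proof of claim]
Let $T$ have at most $2^L$ distinct rows, and let $U$ have at most $2^L$ distinct columns. For each $u$,
partition $\cH$ into at most $2^L$ classes $A_i(u)$ according to the row of $T$ indexed by $(x,u)$. For each
$y$, partition $\cH$ into at most $2^L$ classes $B_j(y)$ according to the column of $U$ indexed by $(w,y)$.
Note that Alice's partition does not depend on $y$, and Bob's does not depend on $u$. For $A \subseteq \cH$
and a seed $v$, let
\[
  c_v(A) = \big|\{ (x,x') \in A^2 : x(v) = x'(v) \}\big| .
\]

Fix $u,y,i,j$, and let $(x,w)$ range over $A_i(u) \times B_j(y)$. On this set, the entry of $U$ is a function
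$\sigma(x)$ of $x$ alone, and the entry of $T$ is a function $\tau(w)$ of $w$ alone. For
$a,b \in R_{10t}^k$, define
\[
  \alpha(a) = \sum_{x \in A_i(u) \,:\, x(y) = a} \sigma(x), \qquad
  \beta(b) = \sum_{w \in B_j(y) \,:\, w(u) = b} \tau(w) .
\]
Then $\|\alpha\|_2^2 \leq c_y(A_i(u))$ and $\|\beta\|_2^2 \leq c_u(B_j(y))$. By Lemma~\ref{lem:character} and
\eqref{eq:sizes}, the entries of $H \circ T \circ U$ on this set have a sum of modulus
\[
  \Big| \sum_{a,b} \alpha(a)\beta(b)\chi(\inn{a,b}) \Big|
  \leq W^{5.25k} \sqrt{c_y(A_i(u))} \sqrt{c_u(B_j(y))} .
\]
Write $F(u,y) = \sum_i \sqrt{c_y(A_i(u))}$ and $G(u,y) = \sum_j \sqrt{c_u(B_j(y))}$. Summing over $i,j$,
averaging over $u,y$, and applying Cauchy--Schwarz,
\begin{equation}
\label{eq:FG}
  \big|\E[H \circ T \circ U]\big| \leq \frac{W^{5.25k}}{|\cH|^2}\, \E_{u,y}[FG]
  \leq \frac{W^{5.25k}}{|\cH|^2} \sqrt{\E_{u,y}[F^2] \cdot \E_{u,y}[G^2]} .
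\end{equation}

By Lemma~\ref{lem:hash}, every fixed $A \subseteq \cH$ satisfies $\E_y[c_y(A)] \leq |A| + \theta |A|^2$. For
fixed $u$, the classes $A_i(u)$ are fixed sets. So the triangle inequality in $L_2$, followed by
Cauchy--Schwarz and \eqref{eq:large}, gives
\[
  \sqrt{\E_y[F^2]} \leq \sum_i \Big( \sqrt{|A_i(u)|} + \sqrt\theta\, |A_i(u)| \Big)
  \leq \sqrt{2^L |\cH|} + \sqrt\theta\, |\cH| \leq 2\sqrt\theta\, |\cH| .
\]
The same bound holds for $\sqrt{\E_u[G^2]}$, for each fixed $y$. Substituting into \eqref{eq:FG},
\[
  \big|\E[H \circ T \circ U]\big| \leq 4\theta W^{5.25k} = 4W^{-1.75k} \leq W^{-k} . \qedhere
\]
\end{proof}

Since $m \leq 21\log W$, we have $W^{-k} \leq W^{-672} \leq 2^{-32m}$. So Lemma~\ref{lem:criterion} gives
$\sN^{\cV_d}(P) > 20 \log W$.

It remains to choose $D$. Since $d \geq 4$, the number of inputs of each player is at most
\[
  W^{9kd} \cdot \Lambda^{3\ell/2} = W^{9kd + 49.5k} \leq W^{22kd} ,
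\]
and $\log W = 2tD \log p$. Given $n$, take $D = \lfloor n/(44kdt\log p) \rfloor$. If
$n \geq Cd\log d\log\log d$ for a large enough absolute constant $C$, then $D \geq 2$. With this choice, $P$
is an $n$-bit problem and $\log W \geq n/(44kd)$. Together with Claim~\ref{claim:protocol}, this proves
Theorem~\ref{thm:main}. \qed

\section{Solving Every Problem with Few Queries}
\label{sec:upper}

To match the lower bound, we use halfspace queries to confine the input to a set that is so sparse that
\emph{all} of its subsets have small VC dimension. One further query then gives the answer. The sparse sets
come from a random construction of the kind used for subspace-evasive sets \cite{PR04}.

\begin{lemma}
\label{lem:sparse}
Let $r \geq 2$ be even, and let $J = 2^{\lceil 8n/r \rceil + 4}$. There are vectors $a_x, b_y \in [J]^r$, for
$x,y \in \{0,1\}^n$, such that the matrix $(\inn{a_x,b_y})_{x,y}$ has no constant $r \times r$ submatrix.
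\end{lemma}

\begin{proof}
Choose all the vectors independently and uniformly. A uniform vector in $[J]^r$ lies in a given affine
subspace of $\bR^r$ of dimension at most $r/2$ with probability at most $J^{-r/2}$. Fix $r$ rows and $r$
columns, and call their vectors $a_1,\dots,a_r$ and $b_1, \dots, b_r$.

If the $a_i$ span a space of dimension less than $r/2$, then at least $r/2$ of them lie in the span of their
predecessors, and each of those spans has dimension less than $r/2$. By a union bound over the positions,
this has probability at most $2^r J^{-r^2/4}$.

Otherwise, condition on the $a_i$ and on $b_1$. For the submatrix to be constant, each other $b_j$ must
satisfy $\inn{a_i,b_j} = \inn{a_i,b_1}$ for all $i$. This confines $b_j$ to an affine subspace of dimension
at most $r/2$, so the probability is at most $J^{-r(r-1)/2} \leq J^{-r^2/4}$.

There are at most $2^{2nr}$ submatrices. So the expected number of constant ones is at most
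\[
  2^{2nr + r + 1}J^{-r^2/4} \leq 2^{r+1-r^2} < 1 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $P$ be any $n$-bit problem, and apply Lemma~\ref{lem:sparse} with $r = 2\lfloor d/4 \rfloor$. The players
find the value $c = \inn{a_x,b_y} \in [rJ^2]$ by binary search, using
$\lceil \log(rJ^2) \rceil = O(n/d + \log d)$ queries of the form ``$\inn{a_x,b_y} \geq c'$''. The rows of
such a query are halfspaces in $\bR^r$, so its VC dimension is at most $r+1 \leq d$.

They then query the matrix $M_c$ defined by
\[
  M_c(x,y) = 1 \iff P(x,y) = 1 \text{ and } \inn{a_x,b_y} = c ,
\]
which returns $P(x,y)$. This matrix has no $r \times r$ all-1 submatrix. If it shattered $2r$ columns, then
at least $2^r \geq r$ rows would equal 1 on the first $r$ of them. Hence $\vc(M_c) < 2r \leq d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bpp}]
Theorem~\ref{thm:upper} shows that (3) implies (2), and (2) trivially implies (1). Assume (1), and write
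$d = d(n)$. For each $n$ with $n \geq Cd\log d\log\log d$, let $P_n$ be the problem from
Theorem~\ref{thm:main}. For all other $n$, let $P_n$ be constant. This family has randomized cost
$O(\log n \log\log n)$, so it belongs to $\BPP$. Therefore $n/(Cd) \leq \poly\log n$ for the first kind of
$n$. For the second kind, $n/d < C\log n \log\log n$ by definition. This gives (3).
\end{proof}

\section{Discussion and Open Problems}
\label{sec:discussion}

Two aspects of Theorem~\ref{thm:main} could be improved. The factor $\log\log d$ appears because products of
$\log d$ functions can be tested only over a field of size $\poly\log d$ in our construction. Also, the hard
problem depends on a greedy choice of $\cH$, unlike the explicit problems in Theorems~\ref{thm:dichotomy}
and~\ref{thm:iip}.

\begin{question}
Is there an explicit total problem of randomized cost $O(\log d)$ that requires $\Omega(n/d)$ queries to
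$\cV_d$?
\end{question}

The hard problem in Theorem~\ref{thm:dichotomy} has VC dimension at most $1200d$. We do not know whether
increasing the dimension by one is already enough.

\begin{question}
For every $d$, is there a problem in $\CCC \cap \cV_{d+1}$ that requires $\Omega(n)$ queries to $\cV_d$?
\end{question}

Finally, our lower bounds hold against nondeterministic protocols, but not against protocols that may call a
nondeterministic protocol as a subroutine. A positive answer to the next question would extend both
Theorem~\ref{thm:dichotomy} and the separation of \cite{WW26}. It would require a problem with two-sided
error.

\begin{question}
Is it true that $\CCC \not\subseteq \mathsf{P}^{\mathsf{NP}^{\cQ}}$ for every non-universal oracle $\cQ$?
\end{question}

\end{document}
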